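\documentclass[12pt]{amsart}
\usepackage{amssymb}

\begin{document}

\title[Nontangential weak type $(1,1)$ bounds]{The normalized weak type $(1,1)$ bounds for nontangential maximal functions grow like $\sqrt d$ for cubes and tend to $1$ for round balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M^\tau$ be the Hardy--Littlewood maximal function in $\mathbb R^d$ with aperture $\tau$, so that $M^0$ is the centered one. A point mass shows that its weak type $(1,1)$ constant is at least $(1+\tau)^d$. We prove that for cubes and every fixed $0<\tau<\log 4-1$, the best constant has exact order $\sqrt d\,(1+\tau)^d$. For euclidean balls, and for $\ell_q$ balls with $1<q<\infty$, we prove that it is $(1+o(1))(1+\tau)^d$ for every fixed $0<\tau<1$. For these balls, this solves the problem of Stein and Str\"omberg at all small positive apertures.
\end{abstract}

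\maketitle

\section{Introduction and results.}

Fix a norm on $\mathbb R^d$ with closed unit ball $B$. We write $B(z,r)=z+rB$ and $\tau B(z,r)=B(z,\tau r)$. When $B$ is the cube $Q_d=[-1,1]^d$ we also write $Q(z,r)$. For $0\le\tau<1$, the maximal function of aperture $\tau$ is
\begin{equation}\label{def}
M^\tau f(x):=\sup\left\{\frac1{|B(z,r)|}\int_{B(z,r)}|f| \;:\; r>0,\ \|x-z\|\le\tau r\right\}.
\end{equation}
Let $c(B,\tau)$ be the least $c$ such that
\begin{equation}\label{weak}
\alpha\,|\{M^\tau f>\alpha\}|\le c\,\|f\|_1
\end{equation}
for all $\alpha>0$ and $f\in L^1$. Approximating a Dirac delta gives $c(B,\tau)\ge(1+\tau)^d$, so the quantity to study is
$$
\kappa(B,\tau):=(1+\tau)^{-d}\,c(B,\tau)\ge1.
$$
The balls in (\ref{def}) lie inside $B(x,(1+\tau)r)$. Hence $M^0f\le M^\tau f\le(1+\tau)^dM^0f$, and
\begin{equation}\label{compare}
\kappa(B,\tau)\le c(B,0)\le(1+\tau)^d\kappa(B,\tau).
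\end{equation}
Stein and Str\"omberg \cite{StSt} asked how the centered constant $c(B,0)=\kappa(B,0)$ depends on $d$. The same question can be asked about $\kappa(B,\tau)$, and by (\ref{compare}) theirs is the limiting case $\tau\to0$. For cubes we obtain matching upper and lower bounds.

\vskip .3cm
\noindent{\bf Theorem 1.} {\em For all $d\ge1$ and $0<\tau<1$,
$$
\frac{\log4-1-\tau}{25000}\,\sqrt d\;\le\;\kappa(Q_d,\tau)\;\le\;22\,\sqrt{\frac d\tau}\,\log\frac2\tau .
$$
In particular, $c(Q_d,\tau)=\Theta\big(\sqrt d\,(1+\tau)^d\big)$ for every fixed $\tau$ with $0<\tau<\log4-1=0.386\ldots$}
\vskip .3cm

For round balls we obtain the best constant itself, up to an exponentially small relative error. Roundness is measured by one value of the modulus of convexity,
$$
\delta(B):=\inf\left\{1-\|u+v\|/2\;:\;u,v\in B,\ \|u-v\|\ge1/2\right\}.
$$

\vskip .3cm
\noindent{\bf Theorem 2.} {\em For every norm on $\mathbb R^d$ and every $0<\tau<1$,
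$$
1\le\kappa(B,\tau)\le\left(1+\sqrt{37\,d\log(4d)}\;e^{-\tau\delta(B)d/2}\right)^2 .
$$}
\vskip .3cm

By Clarkson's theorem \cite{Cl}, $\delta(B)$ is bounded below independently of $d$ when $B$ is an $\ell_q$ ball with $1<q<\infty$ fixed. For these balls $c(B,\tau)=(1+o(1))(1+\tau)^d$, even if $\tau$ tends to $0$, provided $\tau d/\log d\to\infty$. For an arbitrary norm we shall also see that
\begin{equation}\label{general}
\kappa(B,\tau)\le22\,d\log(2/\tau),
\end{equation}
so at a fixed aperture the factor $\log d$ in the Stein--Str\"omberg bound is not needed.

Earlier work in high dimensions has concentrated on $\tau=0$. There, $L^p$ bounds independent of $d$ hold for all $p>1$ in the case of euclidean balls \cite{St}, of $\ell_q$ balls \cite{Mu} and of cubes \cite{Bo}. At $p=1$, Stein and Str\"omberg proved that $c(B,0)=O(d\log d)$ for all norms, and $O(d)$ for the euclidean norm. Spector and Stockdale \cite{SpSt} recently improved the euclidean bound to $O(\sqrt d\log d)$. Aldaz \cite{A} discovered that $c(Q_d,0)\to\infty$. Aubrun \cite{Au} obtained the rate $(\log d)^{1-o(1)}$, and Iakovlev and Str\"omberg \cite{IS} the rate $d^{1/4}$. The exact value of $c(B,0)$ for $d=1$ is due to Melas \cite{Me}.

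The operators $M^\tau$ were studied on the line, in connection with regularity, by Ramos \cite{R}. In high dimensions we know of no earlier estimates for them beyond those that follow from (\ref{compare}). Note that (\ref{compare}) does not transfer lower bounds from $\tau=0$ to a fixed $\tau>0$, so even the unboundedness of $\kappa(Q_d,\tau)$ requires a new example. In the other direction, the lower bound of Theorem 1 does pass to $c(Q_d,0)$.

Two questions are not settled here. The first is the exact order for cubes at $\tau=0$. Theorem 1 gives $\kappa(Q_d,\tau)=d^{1/2+o(1)}$ when $\tau\le1/3$ and $\tau=d^{-o(1)}$, but at $\tau=1/d$ our upper bound is only $O(d\log d)$. The second is the range $\log4-1\le\tau<1$, where for cubes we have the upper bound $O(\sqrt d)$ but no matching example.

A few words about the methods and their sources. The upper bounds are covering arguments. The reduction to a bounded range of radii (Claim 2) uses a selection in the style of C\'ordoba and Fefferman \cite{CF}. It is a relative of the localization arguments in \cite{StSt}, \cite{L} and \cite{NT}. The main new point is Claim 3. Seen from a point carrying mass, the level set of $M^\tau f$ is monotone in each coordinate near the faces of a cube. One can then use the familiar fact that a monotone Boolean function has total influence $O(\sqrt d)$, cf.\ \cite{O}. The monotonicity used in Claim 4 is of the kind found by Kneser for parallel sets \cite{K}.

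The lower bounds in \cite{A} and \cite{Au} start from the measure of Men\'arguez and Soria \cite{MS}, which has a Dirac delta at each point of $\mathbb Z^d$. We keep only the points satisfying some random parity checks. This is an adaptation of the random linear codes that Elias \cite{E} used for the erasure channel. The checks are arranged so that cubes of many different sizes produce averages of the same height.

\section{Proofs.}

We treat the upper bounds first. Fix $0<\tau<1$ and $f\in L^1$, and write $\mu=|f|\,dx$. The set $\{M^\tau f>\alpha\}$ is the union of the balls $\tau B(z,r)$ such that $\mu B(z,r)>\alpha|B(z,r)|$. Since $r$ can be slightly increased, it is also the union of their interiors. So it is enough to estimate finite unions.

We shall cut such a union into disjoint pieces, serving the largest balls first, and charge each piece to the mass in the corresponding ball. The problem is then to bound the total charge received by one point $y$. The first claim rewrites this charge in terms of densities in balls centered at $y$.

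\vskip .2cm
{\em Claim 1: Let $R_1\ge\dots\ge R_N>0$, and let $P_j\subset B(y,R_j)$ be measurable. Put $U_0=\emptyset$, $U_j=P_1\cup\dots\cup P_j$ and $\phi_j(R)=|U_j\cap B(y,R)|/|B(y,R)|$. Then
\begin{equation}\label{tele}
\sum_{j=1}^N\frac{|U_j\setminus U_{j-1}|}{|B(y,R_j)|}\le1+\sum_{j=1}^{N-1}\big(\phi_j(R_j)-\phi_j(R_{j+1})\big).
\end{equation}}
\vskip .2cm

{\em Proof.} Since $U_j\setminus U_{j-1}\subset B(y,R_j)$, the $j$-th term on the left is $\phi_j(R_j)-\phi_{j-1}(R_j)$. Regroup the terms, and use $\phi_0=0$ and $\phi_N(R_N)\le1$. \qed
\vskip .2cm

Consider balls $B_j=B(z_j,r_j)$ with $r_1\ge\dots\ge r_N$, and set
$$
E_j:=\tau B_j\setminus\bigcup_{i<j}\tau B_i,\qquad W:=\sum_{j=1}^N\frac{|E_j|}{(1+\tau)^d|B_j|}.
$$
For $L\ge1$, let $w(L)$ be the supremum of $W$ over all such families in which the balls $B_j$ have a common point and $r_1\le Lr_N$. Deleting some of the balls can only enlarge the remaining sets $E_j$. Splitting a family according to the radii, we therefore get
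\begin{equation}\label{split}
w(L)\le\left(1+\frac{\log L}{\log L_0}\right)w(L_0)\qquad(L_0>1).
\end{equation}

\vskip .2cm
{\em Claim 2: For every norm, $\kappa(B,\tau)\le2+2\,w(2/\tau)$.}
\vskip .2cm

{\em Proof.} Let $B_1,\dots,B_N$ have nonincreasing radii and satisfy $\mu B_j>\alpha|B_j|$. Going through the balls in order, mark $B_j$ if the part of $B_j$ outside the previously marked balls has $\mu$ measure greater than $\alpha|B_j|/2$. These parts are disjoint, so
\begin{equation}\label{marked}
\sum_{B_k\text{ marked}}|B_k|\le\frac2\alpha\|f\|_1 .
\end{equation}
Let $\rho(y)$ be the largest radius of a marked ball containing $y$, with $\rho(y)=0$ if there is none. Whether or not $B_j$ is marked, the set
$$
A_j:=B_j\cap\{\rho\ge r_j\}
$$
satisfies $\mu A_j>\alpha|B_j|/2$.

If $B_j$ meets a marked ball $B_k$ with $r_k>2r_j/\tau$, then $\tau B_j\subset B_j\subset(1+\tau)B_k$. By (\ref{marked}), all these sets $\tau B_j$ together cover a measure at most $2(1+\tau)^d\|f\|_1/\alpha$. Discard them, and form the sets $E_j$ from the remaining family. Then
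$$
\Big|\bigcup_j\tau B_j\Big|=\sum_j|E_j|\le\frac2\alpha\int\sum_{j:\,y\in A_j}\frac{|E_j|}{|B_j|}\,d\mu(y).
$$
If $B_j$ was not discarded and $y\in A_j$, then $\tau\rho(y)/2\le r_j\le\rho(y)$. So the balls in the inner sum contain $y$, and their radii differ by a factor at most $2/\tau$. Hence the inner sum is at most $(1+\tau)^dw(2/\tau)$. \qed
\vskip .2cm

If all the $B_j$ contain $y$, the disjoint sets $E_j$ lie in $B(y,(1+\tau)r_1)$, so $w(L)\le L^d$. Taking $L_0=1+1/d$ in (\ref{split}) we obtain
$$
\kappa(B,\tau)\le2+2e\big(1+2d\log(2/\tau)\big)\le22\,d\log(2/\tau),
$$
which is (\ref{general}). For cubes we can do much better.

\vskip .2cm
{\em Claim 3: If $B=Q_d$, then $w(1+\tau)\le1+\frac12\sqrt{\tau d}$.}
\vskip .2cm

{\em Proof.} Suppose the cubes $Q(z_j,r_j)$ contain $0$ and $r_1\le(1+\tau)r_N$. Put
$$
P_j=Q(z_j,\tau r_j),\quad R_j=(1+\tau)r_j,\quad\beta=\frac\tau{1+\tau},\quad a=1-2\beta>0,
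$$
and rescale so that $R_1=1$. Then $1-\beta\le R_j\le1$ and $P_j\subset Q(0,R_j)$, and $W$ is the left hand side of (\ref{tele}) with $y=0$.

Each side of $P_j$ is an interval of length $2\beta R_j$ contained in $[-R_j,R_j]$. Its left endpoint is therefore at most $aR_j\le a$, and its right endpoint is at least $-a$. Thus every union $U=U_j$ has the following property.

\begin{itemize}
\item[$(*)$] If $x\in U$ and $|x_i|>a$, then $x$ stays in $U$ when $x_i$ is replaced by any number of the same sign with absolute value in $[a,|x_i|]$.
\end{itemize}

Fix $R\in[1-\beta,1]$, and let $X$ be uniformly distributed in $Q(0,R)$. Then $\phi(R):=\phi_j(R)=\mathbb P(X\in U)$. Let $\psi_i(R)$ be the proportion of the two faces $\{|x_i|=R\}$ of $Q(0,R)$ that is covered by $U$. Since $U$ is a finite union of cubes, $\phi$ is continuous and piecewise smooth. Differentiating $(2R)^d\phi(R)=|U\cap Q(0,R)|$ gives, for all but finitely many $R$,
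$$
\phi'(R)=\frac1R\sum_{i=1}^d\big(\psi_i(R)-\phi(R)\big).
$$
Let $\xi_i$ be the indicator of the event $|X_i|\ge a$. The $\xi_i$ are independent Bernoulli variables with parameter $p=1-a/R$. By $(*)$,
$$
\psi_i(R)\le\mathbb P(X\in U\mid\xi_i=1)=p^{-1}\,\mathbb E\big(\xi_i\mathbf 1_U(X)\big).
$$
The Cauchy--Schwarz inequality now yields
$$
\phi'(R)\le\frac1{Rp}\,\mathbb E\Big[\Big(\mathbf 1_U(X)-\frac12\Big)\sum_{i=1}^d(\xi_i-p)\Big]
\le\frac{\sqrt{dp(1-p)}}{2Rp}=\frac12\sqrt{\frac{da}{R^2(R-a)}} .
$$
Here $a\le(1-\beta)^2\le R^2$ and $R-a\ge\beta$, so $\phi'(R)\le\frac12\sqrt{d/\beta}$. This bound does not depend on $j$, and $R_1-R_N\le\beta$. By Claim 1, $W\le1+\frac12\sqrt{\beta d}\le1+\frac12\sqrt{\tau d}$. \qed
\vskip .2cm

{\em The upper bound in Theorem 1.} If $\tau d<1$, it follows from (\ref{general}). Suppose $\tau d\ge1$, and apply (\ref{split}) with $L_0=1+\tau$. Since $\log(1+\tau)\ge\tau\log2$, Claim 3 gives
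$$
w(2/\tau)\le\Big(\frac3\tau\log\frac2\tau\Big)\cdot\frac32\sqrt{\tau d}.
$$
By Claim 2, $\kappa(Q_d,\tau)\le2+9\sqrt{d/\tau}\,\log(2/\tau)\le12\sqrt{d/\tau}\,\log(2/\tau)$. \qed
\vskip .2cm

We turn to round balls. The next claim says that if a centered average only counts a set of diameter at most the radius, then the weak type constant is $1$.

\vskip .2cm
{\em Claim 4: Let $G$ be the set of points $x$ for which there exist $R>0$ and a Borel set $A\subset B(x,R)$ with $\operatorname{diam}A\le R$ and $\mu A>\alpha|B(x,R)|$. Then $|G|\le\|f\|_1/\alpha$.}
\vskip .2cm

{\em Proof.} Given $x\in G$, increase $R$ slightly, so that $x$ is an interior point of the convex set $P=\bigcap_{y\in A}B(y,R)$. It is then enough to estimate a finite union of such sets $P_j$, coming from pairs $(A_j,R_j)$ with $R_1\ge\dots\ge R_N$. We have
$$
\Big|\bigcup_jP_j\Big|\le\frac1\alpha\int\sum_{j:\,y\in A_j}\frac{|P_j\setminus\bigcup_{i<j}P_i|}{|B(y,R_j)|}\,d\mu(y).
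$$
Fix $y$ and delete the indices with $y\notin A_j$. This can only increase the inner sum. For the remaining indices $P_j\subset B(y,R_j)$, and $y\in P_j$ because $\operatorname{diam}A_j\le R_j$. So the unions $U_j$ of Claim 1 are star-shaped about $y$. Consequently $R^{-1}(U_j-y)$ shrinks as $R$ grows, and $\phi_j$ is nonincreasing. By (\ref{tele}), the inner sum is at most $1$. \qed
\vskip .2cm

{\em Proof of Theorem 2.} Put $\delta=\delta(B)$ and $\alpha'=(1+\tau)^{-d}\alpha$. If $M^\tau f(x)>\alpha$, there is a ball $B(z,r)$ with $\|x-z\|\le\tau r$ and
$$
\mu B(z,r)>\alpha'|B(x,R)|,\qquad R=(1+\tau)r.
$$
Write $z-x=\tau ru$, and for $y\in B(z,r)$ write $y-z=rv$, where $u,v\in B$. If $\|u-v\|\ge1/2$, then
$$
\|y-x\|\le\tau r\|u+v\|+(1-\tau)r\le R-2\tau\delta r\le(1-\tau\delta)R.
$$
So every point of $A:=B(z,r)\setminus B(x,(1-\tau\delta)R)$ has $\|u-v\|<1/2$. It follows that $\operatorname{diam}A\le r\le R$, and also $A\subset B(x,R)$.

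For $0<t<1$, either $\mu A>(1-t)\alpha'|B(x,R)|$, or else
$$
M^0f(x)>t\alpha'(1-\tau\delta)^{-d}.
$$
Using Claim 4 in the first case and the centered inequality in the second, we get
$$
\kappa(B,\tau)\le\frac1{1-t}+\frac\varepsilon t,\qquad\varepsilon:=c(B,0)\,e^{-\tau\delta d}.
$$
The choice $t=\sqrt\varepsilon/(1+\sqrt\varepsilon)$ gives $\kappa(B,\tau)\le(1+\sqrt\varepsilon)^2$. Finally, (\ref{compare}) and (\ref{general}) at aperture $1/(2d)$ show that $c(B,0)\le37\,d\log(4d)$. \qed
\vskip .2cm

It remains to prove the lower bound in Theorem 1. We construct a periodic sum of Dirac deltas with two properties. First, the typical averages over cubes of all sizes in a fixed interval agree up to a factor $2^{O(\sqrt d)}$. Second, $\Theta(d)$ of these sizes do their work on disjoint sets. One of the $O(\sqrt d)$ dyadic levels must then be shared by at least a constant times $\sqrt d$ of the sizes.

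Assume that $\gamma:=\log4-1-\tau>0$, and let
$$
I:=[1+\tau,\log4]\subset(1,2).
$$
For $s\in I$, let $n(t,s)$ be the number of integers in $[t-s/2,t+s/2]$. This function of $t$ has period $1$. It equals $2$ on a subset of $[0,1)$ of measure $s-1$, which increases with $s$, and it equals $1$ elsewhere.

The integer points of $Q(x,s/2)$ have diameter at most $1\le s/(1+\tau)$. So they lie in a subcube $Q(z,r)\subset Q(x,s/2)$ with $2r=s/(1+\tau)$, and then $\|x-z\|_\infty\le s/2-r=\tau r$. Extending (\ref{def}) to measures in the obvious way, we find that every measure $\nu$ supported on $\mathbb Z^d$ satisfies
\begin{equation}\label{lattice}
M^\tau\nu(x)\ge(1+\tau)^d\,\frac{\nu\,Q(x,s/2)}{s^d}\qquad(s\in I).
\end{equation}

We now choose the measure. Put $p(s)=2-2/s$, and let $[p_0,p_1]$ be the image of $I$ under $p$. On this interval define
$$
F(p):=\log_2\frac2{2-p}-\log_2(1+\tau).
$$
Then $F$ is convex and increasing, $F(p_0)=0$, and
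\begin{equation}\label{F}
F(p(s))=\log_2\frac s{1+\tau},\qquad F'(p(s))=\frac s{\log4}\le1.
\end{equation}
The last inequality is the reason for the restriction on $\tau$. For $0\le v\le1$ and $j=0,\dots,d$, set
$$
F^*(v):=\max_{p_0\le p\le p_1}\big(pv-F(p)\big),\qquad m_j:=\lceil d\,F^*(j/d)\rceil .
$$
We have $0=m_0\le m_1\le\dots\le m_d$. Moreover, for $p\in[p_0,p_1]$,
\begin{equation}\label{legendre}
dF(p)-2\le\max_{0\le j\le d}(pj-m_j)\le dF(p).
\end{equation}
The upper bound is immediate. For the lower bound let $v=F'(p)\in[0,1]$, so that $F^*(v)=pv-F(p)$ by convexity, and take $j=\lfloor dv\rfloor$.

Regard $\mathbb F_2^{m_j}$ as the span of the first $m_j$ basis vectors of $\mathbb F_2^{m_d}$. Choose independent vectors $h_1,\dots,h_d$, with $h_j$ uniformly distributed in $\mathbb F_2^{m_j}$. Let $\nu$ be the counting measure on the lattice
$$
\Gamma:=\Big\{y\in\mathbb Z^d:\ \sum_{j=1}^dy_jh_j=0\Big\}\supset2\mathbb Z^d,
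$$
and let $\varrho$ be the number of points of $\Gamma$ per unit volume. Denote by $\sigma$ the normalized Lebesgue measure on the torus $(\mathbb R/2\mathbb Z)^d$. On this torus define
$$
u_s(x):=\frac{\nu\,Q(x,s/2)}{\varrho\,s^d},\qquad d\mathbb P_s:=u_s\,d\sigma .
$$
Then $\mathbb P_s$ is a probability measure. It is the law of a random point of $\Gamma/2\mathbb Z^d$ plus an independent uniform point of $Q(0,s/2)$. Hence, whatever the $h_j$ are, under $\mathbb P_s$ the coordinates $x_i$ modulo $1$ are independent, with density $n(\cdot,s)/s$.

\vskip .2cm
{\em Claim 5: Let $\lambda:=-\log_2\big(\varrho(1+\tau)^d\big)$ and fix $s\in I$. Choose the $h_j$ at random, and then choose $x$ according to $\mathbb P_s$. With probability at least $3/4$,
$$
|\log_2u_s(x)-\lambda|\le20\sqrt d .
$$}
\vskip .2cm

{\em Proof.} Let $S=\{i:n(x_i,s)=2\}$. This set is independent of the $h_j$, and it contains each $i$ independently with probability $2(s-1)/s=p(s)=:p$.

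The integer points of $Q(x,s/2)$ form a translate of $\{0,1\}^S$, and almost surely at least one of them belongs to $\Gamma$. Therefore $\nu\,Q(x,s/2)=2^D$, where $D$ is the dimension of the space of linear relations among the vectors $h_j$, $j\in S$. By (\ref{F}),
$$
\log_2u_s(x)-\lambda=D-dF(p).
$$

Put $S_j=|S\cap\{1,\dots,j\}|$ and $D_0=\max_{0\le j\le d}(S_j-m_j)\ge0$. The vectors $h_1,\dots,h_j$ span a space of dimension at most $m_j$, so $D\ge D_0$. On the other hand, $2^D$ is the number of subsets $T\subset S$ with $\sum_{i\in T}h_i=0$. If the largest element of $T$ is $j$, this sum is uniformly distributed in $\mathbb F_2^{m_j}$. There are fewer than $2^{S_j}$ such subsets. Thus
$$
\mathbb E(2^D\mid S)\le1+\sum_{j\in S}2^{S_j-m_j}\le(d+1)2^{D_0},
$$
and Jensen's inequality gives $\mathbb E(D-D_0)\le\log_2(d+1)$.

By (\ref{legendre}), $|D_0-dF(p)|\le2+\max_j|S_j-pj|$. By Doob's $L^2$ inequality, the expectation of this maximum is at most $2\sqrt{dp(1-p)}\le\sqrt d$. Altogether,
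$$
\mathbb E\,|D-dF(p)|\le\log_2(d+1)+2+\sqrt d\le5\sqrt d,
$$
and the claim follows from Markov's inequality. \qed
\vskip .2cm

Next let $s_k=1+\tau+150k/d$ for $k=0,\dots,K-1$, where $K$ is as large as possible subject to $s_{K-1}\in I$. Note that $K\ge\gamma d/150$.

\vskip .2cm
{\em Claim 6: There are disjoint sets $V_0,\dots,V_{K-1}$ in the torus, independent of the $h_j$, such that $\mathbb P_{s_k}(V_k)\ge3/4$ for every $k$.}
\vskip .2cm

{\em Proof.} Let $g_s(x)=\prod_{i=1}^dn(x_i,s)/s$, which is the density of $x$ modulo $1$ under $\mathbb P_s$. Define
$$
V_k:=\{x:\ g_{s_k}(x)>g_{s_l}(x)\text{ for all }l\ne k\}.
$$
These sets are disjoint. If $s<s'$ belong to $I$, then $n(t,s)=1$ and $n(t,s')=2$ on a subset of $[0,1)$ of measure $s'-s$. Also $\sqrt{2/s'}-\sqrt{1/s}\ge\sqrt{2/\log4}-1>1/5$. Hence
$$
\int_0^1\sqrt{\frac{n(t,s)\,n(t,s')}{ss'}}\,dt
=1-\frac12\int_0^1\left(\sqrt{\frac{n(t,s')}{s'}}-\sqrt{\frac{n(t,s)}s}\right)^2dt
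\le1-\frac{s'-s}{50}.
$$
It follows that
$$
\mathbb P_{s_k}(g_{s_l}\ge g_{s_k})\le\int_{[0,1]^d}\sqrt{g_{s_k}g_{s_l}}\le e^{-d|s_k-s_l|/50}=e^{-3|k-l|}.
$$
The sum of these bounds over $l\ne k$ is less than $1/4$. \qed
\vskip .2cm

{\em Completing the argument.} By Claims 5 and 6, we can fix $h_1,\dots,h_d$ so that
$$
\sum_{k=0}^{K-1}\mathbb P_{s_k}\Big(V_k\cap\big\{|\log_2u_{s_k}-\lambda|\le20\sqrt d\,\big\}\Big)\ge\frac K2 .
$$
An interval of length $40\sqrt d$ is covered by at most $41\sqrt d$ half open intervals of length $1$. So for some $\alpha>0$ the sets $V_k':=V_k\cap\{\alpha\le u_{s_k}<2\alpha\}$ satisfy
$$
\frac K{82\sqrt d}\le\sum_k\mathbb P_{s_k}(V_k')\le2\alpha\sum_k\sigma(V_k').
$$
They are disjoint, so their union $V$ has
\begin{equation}\label{V}
\alpha\,\sigma(V)\ge\frac K{164\sqrt d}\ge\frac{\gamma\sqrt d}{24600}.
\end{equation}

To obtain a finite measure we truncate, as in \cite{MS} and \cite{A}. For a positive integer $R$, let $\nu_R$ be the restriction of $\nu$ to $[-2,2R+2)^d$. Its total mass is $\varrho(2R+4)^d$. It agrees with $\nu$ on every cube $Q(x,s/2)$ with $x\in[0,2R]^d$ and $s\in I$. By (\ref{lattice}),
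$$
M^\tau\nu_R\ge(1+\tau)^d\varrho\,\alpha
$$
on a subset of $[0,2R]^d$ of measure $(2R)^d\sigma(V)$.

Convolving $\nu_R$ with a probability density supported in $Q(0,\epsilon)$, and replacing each $Q(z,r)$ by $Q(z,r+\epsilon)$, changes this lower bound by a factor that tends to $1$ as $\epsilon\to0$. So (\ref{weak}) gives
$$
c(Q_d,\tau)\ge(1+\tau)^d\,\alpha\,\sigma(V)\left(\frac{2R}{2R+4}\right)^d .
$$
Letting $R\to\infty$ and using (\ref{V}), we conclude that $\kappa(Q_d,\tau)\ge\gamma\sqrt d/25000$. \qed

\begin{thebibliography}{SpSt}

\bibitem[A]{A} J. M. Aldaz, {\em The weak type $(1,1)$ bounds for the maximal function associated to cubes grow to infinity with the dimension}, Ann. of Math. (2) 173 (2011), 1013--1023.

\bibitem[Au]{Au} G. Aubrun, {\em Maximal inequality for high-dimensional cubes}, Confluentes Math. 1 (2009), 169--179.

\bibitem[Bo]{Bo} J. Bourgain, {\em On the Hardy--Littlewood maximal function for the cube}, Israel J. Math. 203 (2014), 275--293.

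\bibitem[Cl]{Cl} J. A. Clarkson, {\em Uniformly convex spaces}, Trans. Amer. Math. Soc. 40 (1936), 396--414.

\bibitem[CF]{CF} A. C\'ordoba and R. Fefferman, {\em A geometric proof of the strong maximal theorem}, Ann. of Math. (2) 102 (1975), 95--100.

\bibitem[E]{E} P. Elias, {\em Coding for two noisy channels}, in: Information Theory, Third London Symposium, Butterworths, 1956, 61--76.

\bibitem[IS]{IS} A. S. Iakovlev and J.-O. Str\"omberg, {\em Lower bounds for the weak type $(1,1)$ estimate for the maximal function associated to cubes in high dimensions}, Math. Res. Lett. 20 (2013), 907--918.

\bibitem[K]{K} M. Kneser, {\em \"Uber den Rand von Parallelk\"orpern}, Math. Nachr. 5 (1951), 241--251.

\bibitem[L]{L} E. Lindenstrauss, {\em Pointwise theorems for amenable groups}, Invent. Math. 146 (2001), 259--295.

\bibitem[Me]{Me} A. D. Melas, {\em The best constant for the centered Hardy--Littlewood maximal inequality}, Ann. of Math. (2) 157 (2003), 647--688.

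\bibitem[MS]{MS} M. T. Men\'arguez and F. Soria, {\em Weak type $(1,1)$ inequalities of maximal convolution operators}, Rend. Circ. Mat. Palermo (2) 41 (1992), 342--352.

\bibitem[Mu]{Mu} D. M\"uller, {\em A geometric bound for maximal functions associated to convex bodies}, Pacific J. Math. 142 (1990), 297--312.

\bibitem[NT]{NT} A. Naor and T. Tao, {\em Random martingales and localization of maximal inequalities}, J. Funct. Anal. 259 (2010), 731--779.

\bibitem[O]{O} R. O'Donnell, {\em Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem[R]{R} J. P. G. Ramos, {\em Sharp total variation results for maximal functions}, Ann. Acad. Sci. Fenn. Math. 44 (2019), 41--64.

\bibitem[SpSt]{SpSt} D. Spector and C. B. Stockdale, {\em The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is $O(\sqrt n\log n)$}, arXiv:2609.05377.

\bibitem[St]{St} E. M. Stein, {\em Some results in harmonic analysis in $\mathbb R^n$, for $n\to\infty$}, Bull. Amer. Math. Soc. (N.S.) 9 (1983), 71--73.

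\bibitem[StSt]{StSt} E. M. Stein and J.-O. Str\"omberg, {\em Behavior of maximal functions in $\mathbb R^n$ for large $n$}, Ark. Mat. 21 (1983), 259--269.

\end{thebibliography}

\end{document}
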